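\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{Definition}{Definition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\operatorname{\mathbb E}}
\def\Pr{\operatorname{\mathbb P}}
\def\En{\mathcal E}
\def\K{\mathcal K}
\def\G{\mathcal G}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\dvec{\boldsymbol d}
\def\one{\boldsymbol 1}
\def\tr{^{\mathrm T}}
\DeclareMathOperator{\logit}{logit}
\DeclareMathOperator{\Cov}{Cov}

\title{The sandwich theorem holds in every host graph of small resistance and for regular combinatorial structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

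\begin{document}
\maketitle

\begin{abstract}
The sandwich conjecture of Kim and Vu, now a theorem, places the random $d$-regular graph between two binomial random graphs of asymptotically equal density when $d\gg\log n$. We show that this is a general property of linear constraints. A uniformly random subgraph with any prescribed degrees, in any host graph, is sandwiched with relative error $O(\sqrt{R\log n})$, where $R$ is the largest effective resistance in a network formed from the edge variances. We assume no regularity, density or expansion, and the error has optimal order for the complete graph. We also prove a sandwich theorem for the regular structures of Kuperberg, Lovett and Peled, which include regular hypergraphs, designs, orthogonal arrays and $t$-wise uniform sets of permutations.
\end{abstract}

\section{Introduction}

The edges of the binomial random graph $\G(n,p)$ are independent, while those of the random regular graph $\G(n,d)$ are tied together by $n$ linear equations. Kim and Vu~\cite{KV} conjectured that monotone properties cannot detect these equations when $d\gg\log n$: there should be a coupling in which $\G(n,p_*)\subseteq\G(n,d)\subseteq\G(n,p^*)$ with probability $1-o(1)$, where $p_*,p^*=(1+o(1))d/n$.

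Kim and Vu obtained the bottom side of this sandwich for a range of $d$. Dudek, Frieze, Ruci\'nski and \v Sileikis~\cite{DFRS} extended it to $d=o(n)$ and to hypergraphs. Both sides were established for dense graphs by Gao, Isaev and McKay~\cite{GIM1}, and for $\min\{d,n-d\}\gg(n\log n)^{3/4}$ by Klimo\v sov\'a, Reiher, Ruci\'nski and \v Sileikis~\cite{KRRS}, who also treated biregular graphs. Gao, Isaev and McKay~\cite{GIM2} reached $\min\{d,n-d\}\gg\log^4n$. Finally, Behague, Il'kovi\v c and Montgomery~\cite{BIM} proved the conjecture in full. See~\cite{GO} for embeddings with irregular degrees, and~\cite{AS} for constraints that depend only on the numbers of edges in the parts of a fixed partition.

The two-sided theorems in~\cite{GIM1,KRRS,GIM2,BIM} concern subgraphs of complete or complete bipartite graphs, and their proofs use this through switchings or asymptotic enumeration. We address the underlying question: \emph{when is a uniformly random $0$--$1$ solution of a linear system sandwiched between two nearly equal product measures?}

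Let $H$ be a connected graph on $n\geq2$ vertices. A $\dvec$-factor of $H$ is a spanning subgraph with degree sequence $\dvec$. For $p\in[0,1]^{E(H)}$, let $H(p)$ be the random subgraph that keeps each edge $e$ independently with probability $p_e$. The bipartite double cover of $H$ has vertices $(v,\pm)$, with $(u,+)$ adjacent to $(v,-)$ whenever $uv\in H$. Let $\tilde H$ be one of its components, so $\tilde H\cong H$ if $H$ is bipartite. Given weights $w_e\geq0$, let $R(w)\in(0,\infty]$ be the largest effective resistance between two vertices of $\tilde H$ when each lift of $e$ has conductance $w_e$.

\begin{theorem}\label{thm:host}
There is an absolute constant $C$ with the following property. Suppose $H$ has a $\dvec$-factor, and let $G$ be a uniformly random one. Put
\[
p_e=\Pr(e\in G),\qquad w_e=p_e(1-p_e),\qquad \eps=C\sqrt{R(w)\log n}.
\]
If $\eps\leq1$, there is a coupling $(G_*,G,G^*)$ with $G_*\sim H(p-\eps w)$, $G^*\sim H(p+\eps w)$ and
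\[
\Pr(G_*\subseteq G\subseteq G^*)\geq1-n^{-10}.
\]
\end{theorem}

Thus a condition on the single-edge probabilities is enough to sandwich the whole distribution.

\begin{Remark}
\begin{itemize}
\item[(a)] For $\G(n,d)$ with $\log n\ll d\leq n/2$, we get $\eps=O(\sqrt{(\log n)/d})$. This order is best possible, since the extreme degrees of $\G(n,d/n)$ are $d\pm\Theta(\sqrt{d\log n})$.
\item[(b)] If $H$ is $D$-regular and edge-transitive, a random $d$-factor has $p_e=d/D$. For example, replace each vertex of a three-dimensional discrete torus of even side by an independent set of size $D/6$. Then $R(w)=O(1/d)$ for $d\leq D/2$. So $d\gg\log n$ suffices, even though the normalised spectral gap may be polynomially small.
\item[(c)] If $H$ is arbitrary and $\dvec$ is half of its degree sequence, then $p_e=1/2$ by complementation. The sandwich holds whenever $R(\one)=o(1/\log n)$.
\end{itemize}
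\end{Remark}

Without symmetry, the edge probabilities can be found from the next result. Write $\logit x=\log\frac{x}{1-x}$, and let $a_{uv}\in\Z^n$ be the indicator vector of $\{u,v\}$.

\begin{theorem}\label{thm:marg}
Let $\dvec\in\Z^n$ have even sum, and let $q\in(0,1)^{E(H)}$ satisfy $\sum_eq_ea_e=\dvec$. Suppose $|\logit q_e-\beta\cdot a_e|\leq\eta$ for some $\beta\in\R^n$ and all $e$. Put
\[
w_e=q_e(1-q_e),\quad R=R(w),\quad Q=\sum_ew_ea_ea_e\tr,\quad \kappa=\max_e\sum_fw_f|a_e\tr Q^+a_f|,
\]
where $Q^+$ is the pseudoinverse. If $R\log n$ and $\kappa^2(R+\eta)$ are at most a sufficiently small absolute constant, then $H$ has a $\dvec$-factor, and a uniformly random one $G$ satisfies
\[
\logit\Pr(e\in G)=\logit q_e+O\bigl(\kappa(R+\eta)\bigr)\qquad\text{for all }e.
\]
\end{theorem}

One consequence concerns the near-regular sandwich conjecture of Gao, Isaev and McKay, which was left open in~\cite{BIM}. With $D=\min\{d,n-d\}$, it was proved in~\cite{GIM2} when $D\gg\log^4n$ and the degrees differ by $o(D/\log n)$.

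\begin{corollary}\label{cor:near}
Suppose $D=\min\{d,n-d\}\gg\log n$ and all entries of the degree sequence $\dvec$ are $d+o(D)$. Then the uniformly random graph with degrees $\dvec$ can be sandwiched, with probability $1-o(1)$, between $\G(n,p_*)$ and $\G(n,p^*)$ with $p_*,p^*=(1+o(1))d/n$.
\end{corollary}

Our second main result applies to the regular combinatorial structures of Kuperberg, Lovett and Peled~\cite{KLP}. Its hypotheses are the symmetry and boundedness conditions under which they studied existence and enumeration.

\begin{theorem}\label{thm:sym}
There is an absolute constant $C$ with the following property. Let $K,\ell\geq2$, and let $A$ be an $n\times m$ integer matrix with $A\one\neq0$ such that
\begin{itemize}
\item[\rm(i)] every column has squared Euclidean norm at most $K$;
\item[\rm(ii)] $\ker A$ is spanned over $\R$ by integer vectors of $1$-norm at most $\ell$;
\item[\rm(iii)] the permutations of $[m]$ that preserve $\ker A$ act transitively.
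\end{itemize}
Let $p\in(0,1)$. Suppose $Ax=pA\one$ has a solution in $\{0,1\}^m$, and let $X$ be a uniformly random one. If
\[
\eps:=C\ell\sqrt{\frac{n\log K\log m}{p(1-p)m}}\leq1,
\]
then $X$ can be coupled with vectors $X^\pm$, each having independent Bernoulli coordinates of mean $p\pm\eps p(1-p)$, so that $\Pr(X^-\leq X\leq X^+)\geq1-m^{-5}$.
\end{theorem}

\begin{Remark}
For simple $t$-$(v,k,\lambda)$ designs we can take $\ell=2^{t+1}$; see~\cite{GJ}. Hence, for fixed $k,t$ and density at most $1/2$, a uniformly random design is sandwiched with $\eps=O(\sqrt{(\log v)/\lambda})$. The case $t=1$ is the two-sided sandwich for regular hypergraphs of degree $\gg\log v$. The theorem also allows $k$ and $t$ to grow. For orthogonal arrays of strength $t$ and for $t$-wise uniform sets of permutations, $\ell$ is again bounded in terms of $t$; see~\cite{KLP}. Whenever $\ell$ is bounded, the sizes of the structure and its complement need only exceed the number of equations by logarithmic factors. We prove nothing about designs with bounded $\lambda$, or about the hitting time conjecture of~\cite{BIM}.
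\end{Remark}

Throughout the paper, $c$ and $C$ are positive absolute constants that may change from line to line. Implicit constants in the proofs are also absolute. We write $t_+=\max\{t,0\}$.

\subsection{Proof ideas}\label{s:ideas}

Theorems~\ref{thm:host} and~\ref{thm:sym} are cases of one statement, which we now formulate. Let $B=-B$ be a finite family of vectors generating a lattice $\Lambda\neq\{0\}$. Assume that the real linear relations among its members are spanned by integer relations of $1$-norm at most $\ell$, where $\ell\geq2$. Fix an integer $N\geq|B|$ and put
\[
L=\log N,\qquad \delta=1/(10\ell).
\]
Choose coordinates in which $\Lambda=\Z^r$, and give $\T=(\R/2\pi\Z)^r$ its Haar probability measure. For $\theta\in\T$, represent $\theta\cdot y$ in $(-\pi,\pi]$ and put $\|\theta\|=\max_{y\in B}|\theta\cdot y|$. Let $\K_t$ be the set of $\xi\in\R^r$ with $|\xi\cdot y|\leq t$ for all $y\in B$.

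For $t\leq2\delta$, projection maps $\K_t$ bijectively onto $\{\theta:\|\theta\|\leq t\}$. Indeed, a short relation applied to the numbers $\theta\cdot y$ gives a multiple of $2\pi$ of modulus less than $2\pi$, hence zero. So these numbers have the form $\xi\cdot y$. We identify the two sets.

A \emph{system} is a family $(a_e)_{e\in E}$ of members of $B$, with repetition allowed. A \emph{Gibbs measure} is a probability measure proportional to $\prod_e\lambda_e^{x_e}$, with all $\lambda_e>0$, on a nonempty \emph{fibre} $\{x\in\{0,1\}^E:\sum_ex_ea_e=b\}$. For weights $w\geq0$, define
\[
\En_w(\theta)=\sum_ew_e\bigl(1-\cos(\theta\cdot a_e)\bigr),\qquad Q_w=\sum_ew_ea_ea_e\tr.
\]
Subsets of $E$ are identified with their indicator weights. Inequalities between the functions $\En_w$ are meant pointwise on $\T$. Note that $\sqrt{\En_w}$ is subadditive.

\begin{Definition}
The weights $w$ are \emph{$\rho$-stiff} if, with $\gamma:=\rho L/\delta^2$,
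\begin{itemize}
\item[\rm(S1)] $\|\theta\|^2\leq\rho\,\En_w(\theta)$ for all $\theta\in\T$;
\item[\rm(S2)] for every $s>0$, a subset of $\{\En_w\leq s\}$ whose points are at mutual distances greater than $\delta$ has at most $e^{\gamma s}$ elements.
\end{itemize}
\end{Definition}

If $w$ is $\rho$-stiff and $\En_{w'}\geq\alpha\En_w$, then $w'$ is $(\rho/\alpha)$-stiff. Condition (S1) also gives
\begin{equation}\label{eq:basic}
y\tr Q_w^{-1}y\leq\rho\quad(y\in B),\qquad\qquad \En_F\leq\rho|F|\,\En_w\quad\text{for every system }F.
\end{equation}
If all $w_e\leq1$, then taking $\|\theta\|=1$ shows that $\rho\geq1/(2|E|)$. By ``$\gamma$ is small'' we mean that it is at most a suitable absolute constant. If $w\leq1$ and $|E|\leq N^7$, this forces $N$ to be large.

\begin{theorem}\label{thm:master}
There is an absolute constant $C$ with the following property. Let $X$ follow a Gibbs measure on a system with $|E|\leq N$. Let $p=\E X$, and suppose that the weights $w_e=p_e(1-p_e)$ are $\rho$-stiff. If $\eps:=C\sqrt\gamma\leq1$, then $X$ can be coupled with product Bernoulli vectors $X^\pm$ of means $p\pm\eps w$ so that $\Pr(X^-\leq X\leq X^+)\geq1-N^{-5}$.
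\end{theorem}

As in~\cite{KV,GIM1,GIM2,BIM}, we reveal $X$ gradually and show that the conditional probabilities stay near their predicted values. We follow these probabilities as martingales, in the spirit of the localization schemes of Chen and Eldan~\cite{CE}. This requires the following estimate.

\begin{theorem}\label{thm:cov}
Let $X$ follow a Gibbs measure on a system with $|E|\leq N$. Suppose the variances $w_e$ of its coordinates are at least $N^{-20}$ and are $\rho$-stiff, with $\gamma$ small. Then, for every $e$,
\[
|\Cov(X_e,X_f)|\leq C\rho w_ew_f\quad(f\neq e),\qquad \sum_{f\neq e}\frac{\Cov(X_e,X_f)^2}{w_f}\leq C\rho w_e^2.
\]
\end{theorem}

To prove it, take independent copies $X,X'$. Given $X+X'$, the difference $X-X'$ is a uniformly random signing, with sum zero, of the set $W$ on which they differ. Duplicating variables is an old device~\cite{Gin}; see~\cite{CI} for its use with orientations and factors. Here it removes all asymmetry from the problem. The Fourier integrand becomes a product of cosines, as for Eulerian orientations~\cite{IMZ}. When $W$ is stiff, Section~\ref{s:sign} controls ratios of such integrals by convexity, without evaluating them.

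The difficulty is that $W$ is produced by the very measure we wish to understand. In Section~\ref{s:swap} we show that the probability that $W$ is bad is either extremely small or not very small. We then move continuously to our measure from one for which the first alternative is clear.

\section{Sandwich}

In this section we deduce Theorem~\ref{thm:master} from Theorem~\ref{thm:cov}, and then prove Theorems~\ref{thm:host} and~\ref{thm:sym}. A single process gives both sides of the sandwich.

\subsection{Proof of Theorem~\ref{thm:master}}

First we remove nearly deterministic coordinates. While some coordinate takes one of its two values with probability less than $N^{-10}$, condition on the other value and delete that coordinate. In total, this changes the law of $X$ by at most $N^{-9}$ in total variation, and the two product measures by $O(N^{-8})$. By~\eqref{eq:basic}, the new variances are $2\rho$-stiff. We may also replace $X_e,a_e$ by $1-X_e,-a_e$. So we assume that $N^{-10}\leq p_e\leq1/2$ for all $e$, and obtain failure probability $O(N^{-8})$.

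Let $t_e=\logit p_e\in[-10L,0]$ and $T=\lfloor\log(c_0/\gamma)\rfloor$, where $c_0$ is a small constant. We may assume $\gamma\leq c_0$, so $0\leq T=O(L)$. Give each $e$ an independent rate one Poisson clock on $(t_e,T]$. When it rings at a time $t\leq0$, an observer is told $X_e$ if $X_e=0$, and sees nothing otherwise. When it rings at a time $t>0$, the observer is told $X_e$ in either case.

Given the observations up to time $t$, the unrevealed coordinates follow a Gibbs measure, in which $\lambda_e$ has been multiplied by $\exp((\min\{t,0\}-t_e)_+)$. Let $q_e(t)$ and $w_e(t)$ be the conditional mean and variance of $X_e$. The observations form a Markov jump process. For $t>t_e$, an unrevealed $e$ is revealed as $0$ at rate $1-q_e(t-)$, and as $1$ at rate $q_e(t-)\mathbf 1_{t>0}$.

We can therefore generate the observations from independent unit intensity Poisson processes $\Pi_e$ on $(t_e,T]\times[0,1]$, by the following rule:
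\begin{equation}\label{eq:rule}
\text{at }(t,u)\in\Pi_e,\text{ an unrevealed $e$ is revealed as }
\begin{cases}0&\text{if }u>q_e(t-),\\ 1&\text{if }u\leq q_e(t-)\text{ and }t>0.\end{cases}
\end{equation}
At time $T$ we sample $X$ from its conditional law.

Define deterministic functions by
\[
\logit\bar q_e(t)=t_e+(\min\{t,0\}-t_e)_+,\qquad \logit q_e^\pm(t)=\logit\bar q_e(t)\pm\zeta(t),
\]
where $\zeta(t)=C_0\sqrt{\rho L}\,e^{t_+/2}$. Here $C_0$ is a large constant, and $c_0$ is chosen afterwards, small enough that in particular $\zeta(T)\leq1/10$.

\begin{claim}\label{claim}
With probability $1-O(N^{-8})$, we have $q_e^-(t)\leq q_e(t)\leq q_e^+(t)$ for all $t\leq T$ and all $e$ unrevealed at time $t$.
\end{claim}

We prove the claim in Section~\ref{s:claim}. Run~\eqref{eq:rule} twice more on the same points, with $q_e^+$ and with $q_e^-$ in place of $q_e$. Call these the upper and lower processes. Let $X_e^+=0$ exactly when the upper process reveals $e$ as $0$, and let $X_e^-=1$ exactly when the lower process reveals $e$ as $1$. Both depend only on $\Pi_e$, so each of $X^\pm$ has independent coordinates.

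Suppose the event of the claim holds. If $X_e^-=1$, then $e$ survives to time $0$ in the true process, and its first point at a positive time reveals it as $1$. If $X_e^+=0$, then the point responsible for this is not preceded by any point of $\Pi_e$ at a positive time. The true process therefore reveals $e$ as $0$, at that point or earlier. Hence $X^-\leq X\leq X^+$.

On $(t_e,0)$ we have $(\log\bar q_e)'=1-\bar q_e$ and $|q_e^\pm(t)-\bar q_e(t)|\leq2\zeta(0)e^t$. Thus, in either auxiliary process,
\begin{equation}\label{eq:survive}
\Pr(e\text{ is unrevealed at time }t)=\frac{p_e}{\bar q_e(t)}\,e^{-t_++z},\qquad\text{where }|z|\leq2\zeta(0).
\end{equation}
Also $\bar q_e(0)=1/2$ and $\int_0^Te^{-t}q_e^\pm(t)\,dt=\frac12+O(\zeta(0)+e^{-T})$. It follows that
\[
\E X_e^\pm=p_e\bigl(1+O(\zeta(0)+e^{-T})\bigr)=p_e+O(\sqrt\gamma\,w_e).
\]
Independently thinning $X^-$ and enlarging $X^+$ gives the stated means. \qed

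\subsection{Proof of Claim~\ref{claim}}\label{s:claim}

Let $T_1$ be the infimum of the times at which the bounds of the claim fail. Let $T_2$ be the infimum of the times at which
\begin{equation}\label{eq:energy}
\En_{w(t)}\geq e^{-t_+}\En_w/80
\end{equation}
fails. Each is infinite if there is no such time up to $T$.

For an integer $k\in[-10L-1,T]$, let $Y_e=\bar q_e(k)/7$ if $e$ is unrevealed in the lower process at time $k$, and $Y_e=0$ otherwise. These variables are independent, and $\E Y_e\geq e^{-k_+}w_e/14$ by~\eqref{eq:survive}. Since $\gamma e^T\leq c_0$, Lemma~\ref{l:sample} shows that $\En_Y\geq e^{-k_+}\En_w/28$ for all these $k$, with probability $1-O(N^{-8})$.

Suppose $t\in[k-1,k]$, $t<T_1$ and $Y_e>0$. Then $e$ is unrevealed in the true process, and $\logit q_e(t)$ is within $1.1$ of $\logit\bar q_e(k)$. This gives $w_e(t)\geq Y_e$. Consequently $T_2\geq T_1$ with probability $1-O(N^{-8})$.

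Now fix $e$. Let $Z(t)=\logit q_e(t)-\logit\bar q_e(t)$, frozen just before $e$ is revealed and stopped at $\min\{T_1,T_2\}$. Initially $Z=0$. For unrevealed $f\neq e$, let $j_f=\Cov(X_e,X_f)/w_e(t)$, computed under the current conditional law. Before the stopping time,~\eqref{eq:energy} and Theorem~\ref{thm:cov} give
\begin{equation}\label{eq:j}
|j_f|\leq C\rho e^{t_+}w_f(t),\qquad \sum_fj_f^2/w_f(t)\leq C\rho e^{t_+}.
\end{equation}
The conditional mean of $X_f$ is $q_f+(1-q_e)j_f$ given $X_e=1$, and $q_f-q_ej_f$ given $X_e=0$. By Bayes' rule, revealing $f$ as $0$ or as $1$ changes $Z$ by
\[
-\frac{j_f}{1-q_f}+O\Bigl(\frac{j_f^2}{(1-q_f)^2}\Bigr)\qquad\text{or}\qquad \frac{j_f}{q_f}+O\Bigl(\frac{j_f^2}{q_f^2}\Bigr),
\]
respectively. These jumps are $O(\rho e^{t_+})$.

For $t>0$, the process $Z$ is constant between jumps, and the two linear terms cancel when multiplied by their rates. For $t<0$, only jumps of the first kind occur, and only for $f$ with $t_f<t$. Between jumps, the growth of the Gibbs weights gives $Z'=\sum_{f:t_f<t}j_f$, which again cancels the linear terms. These $f$ have $q_f\leq2e^t$, so $j_f^2/(1-q_f)\leq2e^tj_f^2/w_f(t)$.

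In both cases,~\eqref{eq:j} shows that the drift of $Z$ and the predictable quadratic variation of its martingale part accumulate at rate $O(\rho e^t)$. By Lemma~\ref{l:cited}(f), for each integer $k\in[0,T]$,
\[
\sup_{t\leq k}|Z(t)|\leq C\bigl(\sqrt{\rho e^kL}+\rho e^kL\bigr)\leq C'\sqrt{\rho e^kL}
\]
with probability at least $1-N^{-10}$. Take $C_0$ large and apply a union bound over $e$ and $k$. With probability $1-O(N^{-8})$, we get $T_2\geq T_1$ and $|Z|\leq\zeta/2$ up to and including time $\min\{T_1,T\}$, for every $e$. By right-continuity, $T_1=\infty$ on this event. \qed

\subsection{Proof of Theorem~\ref{thm:host}}\label{s:host}

For a vertex $x=(v,\pm)$ of $\tilde H$, let $\iota(x)$ be $\pm$ the $v$-th unit vector of $\Z^n$. Let $B$ consist of the vectors $y_{xx'}=\iota(x)-\iota(x')$. It contains every $a_e$, and the $a_e$ generate the same lattice $\Lambda$. This lattice consists of the integer vectors with even sum or, if $H$ is bipartite, with equal sums on the two sides.

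Fix a vertex $o$ of $\tilde H$. We have the relations $y_{xx'}=y_{xo}-y_{x'o}$. If $H$ is not bipartite, we also have $y_{xo}+y_{\bar xo}=y_{\bar oo}$, where the bar reverses the sign. These relations express all of $B$ in terms of a linearly independent subfamily, so we can take $\ell=3$. Theorem~\ref{thm:host} now follows from Theorem~\ref{thm:master}, with $N=4n^2$, and the next lemma.

\begin{lemma}\label{l:graph}
Any weights $w$ on $H$ with $R=R(w)<\infty$ are $CR$-stiff, for every $N\geq4n^2$.
\end{lemma}

\begin{proof}
Consider the complex functions on $\tilde H$ that vanish at $o$, as a real Euclidean space with squared norm $\mathcal D(f)=\sum_{xx'\in\tilde H}w_{xx'}|f(x)-f(x')|^2$. By the variational definition of resistance, $|f(x)-f(x')|^2\leq R\,\mathcal D(f)$ for all $x,x'$. The function $f_\theta(x)=e^{i\theta\cdot y_{xo}}-1$ has $\mathcal D(f_\theta)\leq4\En_w(\theta)$. This gives (S1).

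If $\|\theta-\theta'\|>\delta$, then $\|f_\theta-f_{\theta'}\|_\infty>\delta/\pi$. A standard Gaussian vector $g$ in our space has $\E|g(x)|^2\leq2R$ for each $x$, so $\E\|g\|_\infty\leq C\sqrt{RL}$. Applying Lemma~\ref{l:cited}(e) to the ball $\{\mathcal D\leq4s\}$ gives (S2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sym}}

Let $a_e$ be the columns of $A$, and take $B=(\pm a_e)_e$ and $N=2m$. The fibre is invariant under the permutations in (iii), so all $X_e$ have the same mean. This mean is $p$, since $A\one\neq0$. By Theorem~\ref{thm:master}, it suffices to show that the unit weights are $C\beta$-stiff, where $\beta=3n\log(\pi\sqrt K)/m$.

Write $\En=\En_{\one}$, and let $\nu$ have density $e^{-\beta\En}/Z$ on $\T$. The natural map from $(\R/2\pi\Z)^n$ onto $\T$ preserves Haar measure. The box $[-K^{-1/2},K^{-1/2}]^n$ has measure $(\pi\sqrt K)^{-n}$, and the average of $\En$ over it is at most $m/6$. By Jensen's inequality, $-\log Z\leq\beta m/2$. Since the relative entropy of $\nu$ with respect to Haar measure is nonnegative, $\beta\E_\nu\En\leq-\log Z$.

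Each permutation in (iii) induces an automorphism of $\Lambda$ that permutes the $a_e$. As $\nu$ is also even, $\alpha=\E_\nu e^{i\theta\cdot a_e}$ is real and independent of $e$. The bounds above give $\alpha\geq1/2$.

Let $\nu_\phi$ be the translate of $\nu$ by $\phi\in\T$. Then $\E_{\nu_\phi}e^{i\theta\cdot a_e}=\alpha e^{i\phi\cdot a_e}$. The relative entropy of $\nu_\phi$ with respect to $\nu$ is
\[
\beta\,\E_\nu[\En(\theta+\phi)-\En(\theta)]=\alpha\beta\,\En(\phi).
\]
Pinsker's inequality gives $\alpha^2|e^{i\phi\cdot a_e}-1|^2\leq2\beta\En(\phi)$, which implies (S1).

Let $\mathcal P\subseteq\{\En\leq s\}$ be separated as in (S2). By Hoeffding's inequality, $CL/\delta^2$ independent samples from $\nu_\phi$ determine all the angles $\phi\cdot a_e$ to within $\delta/2$, with probability at least $1/2$. They then identify $\phi\in\mathcal P$. Fano's inequality yields $\log|\mathcal P|\leq C\beta sL/\delta^2+2\log2$. If $|\mathcal P|\geq2$, then $\beta s\geq c\delta^2$ by (S1), so the last term can be absorbed. This proves (S2). \qed

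\section{Signings}\label{s:sign}

In this section, $W$ is a system with $|W|\leq N^7$ whose unit weights are $\rho$-stiff, and $\gamma$ is small. Define
\[
g(x)=\max\{|\cos(x/2)|,\tfrac12\},\qquad F(\theta)=\prod_{e\in W}g(\theta\cdot a_e),\qquad I=\int_{\K_{2\delta}}F.
\]
Let $\nu$ be the probability measure with density $F/I$ on $\K_{2\delta}$. On $[-2,2]$ we have $g=e^{-V}$, where $V(x)=-\log\cos(x/2)$ is even and $V''\geq1/4$. Thus $\nu$ is even and the Hessian of $-\log F$ is at least $Q_W/4$ on $\K_{2\delta}$. Lemma~\ref{l:cited}(b) and~\eqref{eq:basic} give
\begin{equation}\label{eq:central}
\E_\nu(\xi\cdot y)^2\leq4\rho\quad(y\in B),\qquad \nu(\K_\delta)\geq1-2Ne^{-\delta^2/(8\rho)}\geq\tfrac12.
\end{equation}

\begin{lemma}\label{l:tail}
We have $\int_{\T\setminus\K_{2\delta}}F\leq\rho N^{-100}I$.
\end{lemma}

\begin{proof}
Put $\tilde\En(\theta)=\min_{\xi\in\K_\delta}\En_W(\theta-\xi)$. By (S1), $\tilde\En\geq s_0:=\delta^2/\rho=L/\gamma$ outside $\K_{2\delta}$. Fix $s=2^js_0$ with $j\geq0$. By (S2), the set $\{s\leq\tilde\En<2s\}$ is covered by at most $e^{2\gamma s}$ translates of $\K_{2\delta}$. Write its intersection with one of them as $\theta_0+U$, where $U\subseteq\K_{2\delta}$. We will show that
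\begin{equation}\label{eq:cell}
\int_{\theta_0+U}F\leq2e^{-s/25}I.
\end{equation}
Summing over the translates and over $j$ then gives the bound $Ce^{-s_0/50}I$. This suffices, because $\rho\geq N^{-7}/2$ and $\gamma$ is small.

Let $x_e=\theta_0\cdot a_e$ and $S=\{e\in W:|x_e|>1\}$. For $|t|\leq1$ and $\xi\in\K_{2\delta}$, define
\[
f_t(\xi)=\exp\Bigl(-\sum_{e\in W\setminus S}V(tx_e+\xi\cdot a_e)\Bigr).
\]
Since $\delta\leq1/20$, on $\K_{2\delta}$ we have
\begin{equation}\label{eq:compare}
F(\theta_0+\xi)\leq e^{-|S|/10}f_1(\xi),\qquad F(\xi)\leq f_0(\xi)\leq e^{\delta^2|S|}F(\xi).
\end{equation}
If $\xi\in U$ and $\xi'\in\K_\delta$, then $\En_W(\theta_0+\xi-\xi')\geq s$, and so
\[
\sum_{e\in W\setminus S}\bigl(x_e+(\xi-\xi')\cdot a_e\bigr)^2\geq2(s-2|S|)_+.
\]
Using $V(u)+V(v)-2V(\frac{u+v}2)\geq(u-v)^2/16$, we obtain
\[
f_{1/2}\bigl(\tfrac{\xi+\xi'}2\bigr)^2\geq e^{(s-2|S|)_+/8}f_1(\xi)f_0(\xi').
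\]
By Lemma~\ref{l:cited}(a), the even function $t\mapsto\int_{\K_{2\delta}}f_t$ is log-concave, hence largest at $t=0$. The same inequality therefore gives
\[
e^{(s-2|S|)_+/8}\int_Uf_1\int_{\K_\delta}f_0\leq\Bigl(\int_{\K_{2\delta}}f_{1/2}\Bigr)^2\leq\Bigl(\int_{\K_{2\delta}}f_0\Bigr)^2\leq e^{2\delta^2|S|}I^2.
\]
Now $\int_{\K_\delta}f_0\geq I/2$ by~\eqref{eq:central} and~\eqref{eq:compare}. Consequently
\[
\int_{\theta_0+U}F\leq2I\exp\bigl(-0.09|S|-(s-2|S|)_+/8\bigr),
\]
which implies~\eqref{eq:cell}.
\end{proof}

Let $\mathcal S_W(y)$ be the set of signings $\sigma\in\{\pm1\}^W$ with $\sum_e\sigma_ea_e=y$.

\begin{lemma}\label{l:sign}
Let $y$ be a sum of at most two members of $B$, with $y\equiv\sum_{e\in W}a_e\pmod{2\Lambda}$. Then $|\mathcal S_W(y)|=(1+O(\rho))2^{|W|}I$. If $\sigma$ is uniform in $\mathcal S_W(y)$, then for all $h\in\R^W$ and $e\in W$,
\begin{itemize}
\item[\rm(a)] $\E e^{h\cdot\sigma}\leq2e^{2\|h\|_2^2}$ and $|\E\sigma_e|\leq C\rho$;
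\item[\rm(b)] if $y=0$, then $|\E\sigma_e\sigma_f|\leq C\rho$ for $f\neq e$, and $\bigl|\sum_{f\neq e}h_f\E\sigma_e\sigma_f\bigr|\leq C\sqrt\rho\,\|h\|_2$.
\end{itemize}
\end{lemma}

\begin{proof}
By orthogonality of characters,
\begin{equation}\label{eq:fourier}
2^{-|W|}\sum_{\sigma\in\mathcal S_W(y)}e^{h\cdot\sigma}=\int_\T e^{-i\xi\cdot y/2}\prod_{e\in W}\cos\bigl(\tfrac12\xi\cdot a_e-ih_e\bigr)\,d\xi.
\end{equation}
Here $\xi$ is any real representative of a point of $\T$. The congruence on $y$ makes the integrand independent of this choice.

For $h=0$, the region $\K_{2\delta}$ contributes $I\,\E_\nu\cos(\xi\cdot y/2)=(1+O(\rho))I$, by~\eqref{eq:central}. Lemma~\ref{l:tail} bounds the rest, which proves the count. The first part of (a) follows from Lemma~\ref{l:tail} and
\[
|\cos(x/2-it)|^2=\cos^2(x/2)+\sinh^2t\leq g(x)^2(1+4\sinh^2t)\leq g(x)^2e^{4t^2}.
\]

Take $h=0$ again. Inserting $\sigma_e$ on the left of~\eqref{eq:fourier} replaces the corresponding cosine by $i\sin(\xi\cdot a_e/2)$, whose modulus is at most $2g(\xi\cdot a_e)$. Put $u_e=\tan(\xi\cdot a_e/2)$, so that $\E_\nu u_e^2=O(\rho)$. As $\nu$ is even,
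\[
\E\sigma_e=(1+O(\rho))\E_\nu[u_e\sin(\xi\cdot y/2)]+O(\rho N^{-100})=O(\rho).
\]
Similarly, if $y=0$, then $\E\sigma_e\sigma_f=-\alpha\E_\nu u_eu_f+O(\rho N^{-100})$, where $\alpha=1+O(\rho)$ does not depend on $e$ or $f$. This is $O(\rho)$.

Finally, $\Phi=\sum_{f\neq e}h_fu_f$ is odd, and $\nabla\Phi=\sum_fz_fa_f$ with $|z_f|\leq|h_f|$. Hence $\nabla\Phi\tr Q_W^{-1}\nabla\Phi\leq\|h\|_2^2$, and Lemma~\ref{l:cited}(b) gives $\E_\nu\Phi^2\leq4\|h\|_2^2$. The last assertion follows by applying the Cauchy--Schwarz inequality to $\E_\nu u_e\Phi$.
\end{proof}

\section{Swaps}\label{s:swap}

Call a measure $\mu$ on a fibre \emph{swap-invariant} if $\mu(x)\mu(x')$ depends only on $x+x'$, for $x,x'$ in the fibre. Gibbs measures have this property. Write $x\triangle x'$ for the set of coordinates on which $x$ and $x'$ differ. If $X,X'$ are independent samples from a swap-invariant measure and $W=X\triangle X'$, then, given $X+X'$, the restriction of $X-X'$ to $W$ is uniform in $\mathcal S_W(0)$.

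\subsection{Two samples differ on a stiff set}

Let $\mu$ be a Gibbs measure on a system with $|E|\leq N$. Suppose that its variances $w$ are $\rho$-stiff and $\gamma$ is small. Call a pair $(x,z)$ \emph{good} if $\En_{x\triangle z}\geq\En_w/2$, and \emph{bad} otherwise. For a good pair, $x\triangle z$ is $2\rho$-stiff. Let $\tau=e^{-c/\rho}$ be the failure probability in Lemma~\ref{l:balance} for $2\rho$-stiff weights. Since $\gamma$ is small, $\tau\leq\rho N^{-100}$.

\begin{lemma}\label{l:good}
If $X\sim\mu$, then for every $z\in\{0,1\}^E$ the pair $(X,z)$ is bad with probability at most $2\tau$. Moreover,
\begin{equation}\label{eq:strong}
\Pr\bigl(\En_{X\triangle z}\geq0.9\,\En_w\bigr)\geq3/4\qquad\text{for every }z.
\end{equation}
\end{lemma}

\begin{proof}
\emph{A path of measures.} Let $M=2N^5$. For each $e\in E$, add a class of $M$ new coordinates with vector $a_e$, and a class of $M$ with vector $-a_e$. The enlarged system $E^+$ has at most $5N^6$ elements. Keep the same right-hand side $b$, and keep the same function $\En_w$ in the definition of a good pair.

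For $t\in[0,1/2]$, consider the measures on the enlarged fibre under which the old coordinates have their original means and the new ones have mean $t$. One example is obtained by sampling from $\mu$ and setting all new coordinates equal to a single Bernoulli variable. Let $\mu_t$ be the unique such measure of maximum entropy. Since $\log\mu$ is affine on the original fibre, $\mu_0=\mu$.

Each $\mu_t$ is swap-invariant. Indeed, if $x+x'=z+z'$, moving equal masses from $x,x'$ to $z,z'$ preserves all means. If $\mu_t(x)\mu_t(x')>0$, optimality first forces $\mu_t(z)\mu_t(z')>0$, because $-u\log u$ has infinite slope at $0$. It then forces the two products to be equal.

The map $t\mapsto\mu_t$ is continuous. The maximum entropy is a concave function of $t$, hence lower semicontinuous on the interval. So every limit point of $\mu_{t'}$ as $t'\to t$ is a maximiser at $t$, and equals $\mu_t$.

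Let $\psi(t)$ be the probability that two independent samples $X,X'$ from $\mu_t$ form a bad pair. This is a continuous function. Put $\psi_0=1/(100|E^+|)$, so $\psi_0>2\tau$.

\smallskip
\emph{The end $t=1/2$.} One admissible measure samples from $\mu$ and independently selects a uniformly random half of each class. Therefore $\mu_{1/2}$ has relative entropy $O(NL)$ with respect to the uniform measure on $\{0,1\}^{E^+}$. Under the uniform measure, the sum over a given class lies outside $[M/4,3M/4]$ with probability at most $2e^{-M/8}$. By the entropy inequality, this event has probability $O(NL/M)$ under $\mu_{1/2}$.

By uniqueness, $\mu_{1/2}$ is invariant under permutations of a class. So $X$ and $X'$ agree on that class with probability $O((NL/M)^2)+e^{-cM}$. If they differ in every class, the pair is good. Hence $\psi(1/2)=O(L^2N^{-7})\leq\psi_0$.

\smallskip
\emph{Self-improvement.} Suppose $\psi(t)\leq\psi_0$. We prove both assertions of the lemma for $\mu_t$ and all $z\in\{0,1\}^{E^+}$. Fix $z$ and put $D_x=\En_{x\triangle z}$. Write $x\approx x'$ if $|D_x-D_{x'}|\leq(D_x+D_{x'})/50$. This implies that each of the two functions is at least $0.96$ times the other. With $W=X\triangle X'$, we have
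\[
D_X-D_{X'}=\sum_{e\in W}(X_e-X'_e)(1-2z_e)\bigl(1-\cos(\theta\cdot a_e)\bigr),\qquad \En_W\leq D_X+D_{X'}.
\]
Conditioning on $X+X'$ and applying Lemmas~\ref{l:sign}(a) and~\ref{l:balance}, we get
\begin{equation}\label{eq:close}
\Pr\bigl((X,X')\text{ is good and }X\not\approx X'\bigr)\leq\tau.
\end{equation}
Thus some $x_0$ satisfies $\Pr(X\not\approx x_0)\leq2\psi_0$. For $e\in E$ we have $\Pr(X_e\neq z_e)\geq w_e$. Together with~\eqref{eq:basic}, this gives
\[
\En_w\leq\E D_X\leq D_{x_0}/0.96+2\psi_0|E^+|\,\En_w.
\]
So $D_{x_0}\geq0.94\,\En_w$, and $D_X\geq0.9\,\En_w$ whenever $X\approx x_0$. This proves~\eqref{eq:strong}.

Now let $(x,z)$ be bad. Apply~\eqref{eq:strong} at both $x$ and $z$. With probability at least $1/2$, the pair $(x,X')$ is good and $D_{X'}\geq0.9\,\En_w$. The latter inequality forces $x\not\approx X'$. By~\eqref{eq:close}, the set of such $x$ has measure at most $2\tau$.

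\smallskip
In particular, $\psi$ takes no value in $(2\tau,\psi_0]$. By continuity $\psi(0)\leq2\tau$, so both assertions hold for $\mu_0=\mu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cov}}

Let $X'$ be an independent copy of $X$, put $W=X\triangle X'$, and write $k_{ef}=\Cov(X_e,X_f)$. Then $2k_{ef}=\E(X_e-X'_e)(X_f-X'_f)$. Lemmas~\ref{l:good} and~\ref{l:sign}(b) give
\[
2|k_{ef}|\leq C\rho\Pr(e,f\in W)+2\tau.
\]
Expanding the four joint probabilities of $(X_e,X_f)$ shows that
\[
\Pr(e,f\in W)=4w_ew_f+2(1-2p_e)(1-2p_f)k_{ef}+4k_{ef}^2\leq4w_ew_f+3|k_{ef}|,
\]
where $p=\E X$. As $\tau\leq\rho w_ew_f$ and $\rho$ is small, the first assertion follows. So does the bound $\Pr(e,f\in W)\leq5w_ew_f$.

For any $h$ with $h_e=0$, the same lemmas and the Cauchy--Schwarz inequality give
\begin{align*}
2\Bigl|\sum_fh_fk_{ef}\Bigr|&\leq C\sqrt\rho\;\E\Bigl[\mathbf 1_{e\in W}\Bigl(\sum_{f\in W}h_f^2\Bigr)^{1/2}\Bigr]+2\tau\|h\|_1\\
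&\leq C\sqrt\rho\,\Bigl(2w_e\sum_f5w_ew_fh_f^2\Bigr)^{1/2}+2\tau\|h\|_1\leq C'\sqrt\rho\,w_e\Bigl(\sum_fw_fh_f^2\Bigr)^{1/2}.
\end{align*}
Taking $h_f=k_{ef}/w_f$ for $f\neq e$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:marg}}

We use the family $B$ of Section~\ref{s:host}.

\begin{lemma}\label{l:score}
Let $\mu$ be as in Lemma~\ref{l:good}, with Gibbs weights $\lambda_e$ and means $p_e$. Then there is $\xi\in\R^n$ such that $\logit p_e=\log\lambda_e-\xi\cdot a_e+O(\rho)$ for all $e$.
\end{lemma}

\begin{proof}
Let $Z(y)$ be the total weight of the fibre with right-hand side $b+y$, and let $\mu^y$ be its Gibbs measure if $Z(y)>0$. For $y,y'\in B$, grouping pairs by their sum $U$ gives
\[
Z(y)Z(y')=\sum_U\lambda^U|\mathcal S_W(y-y')|,\qquad Z(y+y')Z(0)=\sum_U\lambda^U|\mathcal S_W(y+y')|.
\]
Here $U\in\{0,1,2\}^E$ satisfies $\sum_eU_ea_e=2b+y+y'$, while $W=\{e:U_e=1\}$ and $\lambda^U=\prod_e\lambda_e^{U_e}$. By Lemma~\ref{l:sign}, the terms with $\En_W\geq\En_w/2$ are positive and agree in the two sums up to a factor $1+O(\rho)$. By Lemma~\ref{l:good}, the other terms make up at most a fraction $2\tau$ of the second sum. Taking $y'=-y$ shows that $Z(y)>0$.

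Lemma~\ref{l:sign}(a) also gives~\eqref{eq:close} for independent $X\sim\mu^y$ and $X'\sim\mu$. The last paragraph of the self-improvement step uses only this and~\eqref{eq:strong} for $X'$. So, for every $z$, the pair $(X,z)$ is bad with probability at most $2\tau$. Hence the bad terms make up at most a fraction $2\tau$ of the first sum as well. With $s(y)=\log(Z(y)/Z(0))$, we conclude that
\[
s(y)+s(y')=s(y+y')+O(\rho)\qquad(y,y'\in B).
\]
In particular, $s(y_{xx'})=s(y_{xo})-s(y_{x'o})+O(\rho)$. If $H$ is bipartite, define $\xi$ by $\xi\cdot\iota(x)=s(y_{xo})$. Otherwise use $\xi\cdot\iota(x)=\frac12(s(y_{xo})-s(y_{\bar xo}))$, and note that $y_{xx'}=y_{\bar x'\bar x}$. In either case $s(y)=\xi\cdot y+O(\rho)$ on $B$.

By Lemmas~\ref{l:good} and~\ref{l:sign}(a), the means under $\mu^y$ and $\mu$ differ by $O(\rho)$. If $p_e\leq1/2$, then
\[
p_eZ(0)=\lambda_eZ(-a_e)\,\mu^{-a_e}(x_e=0)=(1+O(\rho))\lambda_eZ(-a_e)(1-p_e),
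\]
as required. If $p_e>1/2$, use $\lambda_e(1-p_e)Z(0)=Z(a_e)\mu^{a_e}(x_e=1)$ instead.
\end{proof}

We now take the notation of Theorem~\ref{thm:marg}. Summing the coordinates in the identity $a_e=\sum_fw_f(a_e\tr Q^+a_f)a_f$ shows that $\kappa\geq1$. Give each edge the weight $e^{\beta\cdot a_e}$, which is the same for every $\dvec$-factor when multiplied over its edges.

For $u\geq0$, enlarge the system by $\lceil u\rceil$ batches. For each edge $e$, batch $j$ has two coordinates with vectors $\pm a_e$. Both have the nominal probability $q\in(0,1/2]$ determined by $q(1-q)=w_e\min\{1,u-j+1\}$, and the Gibbs weight $q/(1-q)$. The edge $e$ itself has nominal probability $q_e$. The nominal probabilities solve the linear system with right-hand side $\dvec$. The nominal variances associated with $e$ sum to $(1+2u)w_e$. Let $\varDelta(u)$ be the largest difference, in modulus, between the logits of a true and a nominal probability. Put $\varDelta(u)=\infty$ if the fibre is empty.

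Suppose $\varDelta=\varDelta(u)\leq1/2$. By Lemma~\ref{l:graph}, the true variances are $CR/(1+2u)$-stiff with $N=4n^2(\lceil u\rceil+1)$, so $\gamma=O(R\log n)$ is small. By Lemma~\ref{l:score}, the logit difference at coordinate $i$ is $-\xi\cdot a_i+O(R+\eta)$. Hence the true probability $p_i$ satisfies
\[
p_i-q_i=q_i(1-q_i)\bigl(-\xi\cdot a_i+O(R+\eta+\varDelta^2)\bigr).
\]
Since $\sum_i(p_i-q_i)a_i=0$, we get $Q\xi=\sum_fw_fz_fa_f$ with $z_f=O(R+\eta+\varDelta^2)$. Multiplying by $a_e\tr Q^+$ bounds $\xi\cdot a_e$ and gives $\varDelta\leq C_1\kappa(R+\eta+\varDelta^2)$, for a constant $C_1\geq1$. Therefore, with $\varDelta_0=1/(2C_1\kappa)$,
\begin{equation}\label{eq:gap}
\varDelta(u)\leq\varDelta_0\quad\Longrightarrow\quad\varDelta(u)\leq2C_1\kappa(R+\eta)\leq\varDelta_0/2.
\end{equation}

Let $u\to\infty$ through the integers, with $H$ fixed. Before conditioning on the fibre, the batch sums are independent, identically distributed and symmetric. Their support contains $0$ and generates $\Lambda$, and $\dvec\in\Lambda$. By the local central limit theorem, the fibre is eventually nonempty, and the conditional law of the edges and of any one batch tends to their product law. So $\limsup\varDelta(u)\leq\eta<\varDelta_0$.

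Suppose that $\varDelta(j)\leq\varDelta_0$ for an integer $j\geq1$. The fibre is constant for $u\in(j-1,j]$, and $\varDelta$ is continuous there. So the conclusion of~\eqref{eq:gap} holds on this interval. As $u\downarrow j-1$, the true probabilities in the last batch tend to zero. Thus the fibre without that batch is nonempty, the measures converge to the one at $u=j-1$, and the bound holds at $j-1$. Descending to $u=0$ proves the theorem. \qed

\begin{proof}[Proof of Corollary~\ref{cor:near}]
Let $\bar d$ be the average degree. Apply Theorem~\ref{thm:marg} to $H=K_n$ with
\[
q_{uv}=\frac{\bar d}{n-1}+\frac{d_u+d_v-2\bar d}{n-2}.
\]
A constant vector $\beta$ gives $\eta=o(1)$. All $w_e$ equal $(1+o(1))\bar w$ for some $\bar w=\Theta(D/n)$, so $R=O(1/D)$. The matrix $Q$ differs from $\bar w((n-2)\mathrm{Id}+\one\one\tr)$ by $o(D)$ in the induced $1$-norm. Hence $\|Q^{-1}\|_1=O(1/D)$ and $\kappa=O(1)$. It follows that $\logit p_e=\logit(d/n)+o(1)$ uniformly in $e$, and Theorem~\ref{thm:host} applies with $\eps=o(1)$.
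\end{proof}

\section{Appendix}

We first list the published inequalities that we use. Below, $g$ is a standard Gaussian vector, and $\omega(S)=\E\sup_{h\in S}|h\cdot g|$ for a bounded set $S$.

\begin{lemma}\label{l:cited}
\begin{itemize}
\item[\rm(a)] {\rm(Pr\'ekopa--Leindler; see~\cite{BL})} If nonnegative measurable functions on $\R^r$ satisfy $f(\frac{x+x'}2)^2\geq f_1(x)f_2(x')$ for all $x,x'$, then $(\int f)^2\geq\int f_1\int f_2$.
\item[\rm(b)] {\rm(Brascamp--Lieb~\cite{BL})} Let $\xi$ have density $e^{-U}$ on a convex body, where $\nabla^2U\succeq P\succ0$. Then $\operatorname{Var}\Phi(\xi)\leq\E\nabla\Phi\tr P^{-1}\nabla\Phi$ for smooth $\Phi$. Applied to exponential tilts, this gives $\E e^{y\cdot(\xi-\E\xi)}\leq e^{y\tr P^{-1}y/2}$.
\item[\rm(c)] {\rm(Talagrand; see~\cite[Sections 8.5--8.6]{Ver})} If $\E e^{h\cdot\sigma}\leq2e^{2\|h\|_2^2}$ for all $h$, then for $z\geq0$, with probability at least $1-2e^{-z^2}$,
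\[
\sup_{h\in S}|h\cdot\sigma|\leq C\Bigl(\omega(S)+z\sup_{h\in S}\|h\|_2\Bigr).
\]
\item[\rm(d)] {\rm(\cite[Corollary 3.17]{LT}, \cite[Theorem 4.1.1]{Tropp})} Applying a $1$-Lipschitz function vanishing at $0$ in each coordinate increases $\omega(S)$ by at most a factor $2$. For symmetric $r\times r$ matrices $M_e$, we have $\E\|\sum_eg_eM_e\|_2\leq(2\log(2r)\|\sum_eM_e^2\|_2)^{1/2}$ in the operator norm.
\item[\rm(e)] {\rm(Dual Sudakov inequality; see~\cite[Section 3.3]{LT})} For any norm $\|\cdot\|_*$ on a Euclidean space, the Euclidean unit ball is covered by at most $\exp(C(\E\|g\|_*)^2/t^2)$ balls of $\|\cdot\|_*$-radius $t$.
\item[\rm(f)] {\rm(Freedman's inequality; see~\cite[Lemma 2.1]{vdG})} A continuous-time martingale starting at $0$, with jumps of modulus at most $a$ and predictable quadratic variation at most $v$, ever exceeds $z$ in modulus with probability at most $2\exp(-z^2/(2v+2az))$.
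\end{itemize}
\end{lemma}

The last two lemmas are sparsification statements for the functions $\En_w$. See~\cite{BKMT} for related results on Cayley graphs of finite abelian groups. They use only the definitions of Section~\ref{s:ideas}.

\begin{lemma}\label{l:balance}
Let $u$ be $\rho$-stiff with $\gamma$ small, and let $|v_e|\leq\min\{1,u_e\}$. Let $\sigma\in[-1,1]^E$ be random, with $\E e^{h\cdot\sigma}\leq2e^{2\|h\|_2^2}$ for all $h$. Then, with probability at least $1-e^{-c/\rho}$,
\[
\Bigl|\sum_e\sigma_ev_e\bigl(1-\cos(\theta\cdot a_e)\bigr)\Bigr|\leq\frac{\En_u(\theta)}{50}\qquad\text{for all }\theta\in\T.
\]
\end{lemma}

\begin{proof}
Fix $s\in\{1,2,4,\dots\}$. By (S2), the set $\{\En_u\leq s\}$ is covered by at most $e^{\gamma s}$ sets $\theta_0+\K_\delta$ with $\En_u(\theta_0)\leq s$. Fix one of them. Let $S$ consist of the vectors $(v_e(1-\cos(\theta\cdot a_e)))_e$, where $\theta=\theta_0+\xi$, $\xi\in\K_\delta$ and $\En_u(\theta)\leq s$. Such $\xi$ satisfy $\xi\tr Q_u\xi\leq5\En_u(\xi)\leq20s$. By (S1) and $v_e^2\leq u_e$, each vector in $S$ has squared norm at most $s\min\{2,\rho s\}$.

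With $x_e=\theta_0\cdot a_e$, write
\[
1-\cos(x_e+\xi\cdot a_e)=(1-\cos x_e)+\sin x_e\sin(\xi\cdot a_e)+\cos x_e\,(1-\cos(\xi\cdot a_e)).
\]
We bound the contributions of these three terms to $\omega(S)$. Put $\tilde a_e=Q_u^{-1/2}a_e$, so $\|\tilde a_e\|_2^2\leq\rho$. The first term gives a single vector of $S$ and contributes at most $s\sqrt\rho$. By Lemma~\ref{l:cited}(d), the second contributes at most
\[
2\sqrt{20s}\;\E\Bigl\|\sum_eg_ev_e\sin x_e\,\tilde a_e\Bigr\|_2\leq Cs\sqrt\rho.
\]
Since $1-\cos\sqrt t$ is $\frac12$-Lipschitz for $t\geq0$, the third contributes at most
\[
20s\,\E\Bigl\|\sum_eg_ev_e\tilde a_e\tilde a_e\tr\Bigr\|_2\leq Cs\sqrt{\rho L}.
\]
Here we used $r\leq N$ and $\sum_ev_e^2\|\tilde a_e\|_2^2\,\tilde a_e\tilde a_e\tr\preceq\rho\,\mathrm{Id}$.

Thus $\omega(S)\leq Cs\sqrt\gamma$. By Lemma~\ref{l:cited}(c), $\sup_{h\in S}|h\cdot\sigma|\leq s/200$ except with probability $2\exp(-c\max\{s,1/\rho\})$. Sum over the covering sets and over $s$. With the stated probability, the required inequality holds with $100$ in place of $50$ whenever $\En_u(\theta)\geq1$.

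If $0<\En_u(\theta)<1$, then (S1) shows that $\theta\in\K_{\sqrt\rho}$, and that some real multiple $\theta'\in\K_{\sqrt\rho}$ of $\theta$ has $\En_u(\theta')=1$. For $|x|\leq\sqrt\rho$ we have $1-\cos x=(1+O(\rho))x^2/2$. As $|\sigma_ev_e|\leq u_e$, the ratio of the sum to $\En_u$ changes by $O(\rho)$ between $\theta'$ and $\theta$. If $\En_u(\theta)=0$, then $\theta=0$. This completes the proof.
\end{proof}

\begin{lemma}\label{l:sample}
Let $w$ be $\rho$-stiff, with $|E|\leq N$ and $\gamma$ small. If $Y_e\in[0,1]$ are independent and $\E Y_e\geq w_e$, then $\En_Y\geq\En_w/2$ with probability at least $1-N^{-10}$.
\end{lemma}

\begin{proof}
After scaling the variables down, assume that $\E Y=w$. Let $Y'$ be an independent copy. Given the unordered pairs $\{Y_e,Y_e'\}$, the differences $Y_e-Y'_e$ have independent uniform signs. Lemma~\ref{l:balance}, with $u=w+Y+Y'$ and $v=|Y-Y'|$, shows that
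\[
49\,\En_{Y'}\leq\En_w+51\,\En_Y
\]
with probability at least $1-N^{-20}$. By Markov's inequality, outside a set of $Y$ of probability at most $N^{-10}$, this holds with conditional probability at least $1-N^{-10}$. For such $Y$, average over $Y'$ and use~\eqref{eq:basic} on the exceptional event. We obtain $49(1-N^{-9})\En_w\leq\En_w+51\,\En_Y$, which gives the result.
\end{proof}

\end{document}
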